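\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\bR}{\mathbf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\nr}{\mathrm{near}}
\newcommand{\fr}{\mathrm{far}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The mean-field limit for Coulomb particles]{The mean-field limit for Coulomb particles\\ with a cut-off below $N^{-1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

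\begin{abstract}
We study $N$ classical particles in $\bR^3$, without noise, which attract or repel each other by the Coulomb force in the mean-field scaling. The force is modified only at distances smaller than $N^{-\alpha}$. We prove propagation of chaos towards the Vlasov--Poisson system for $1/2\le\alpha<15/29$, whereas the best earlier result requires $\alpha<5/12$. For $\alpha>1/2$ we show that only a vanishing fraction of the particles ever meets the cut-off. The marginals converge in $L^1$, with an explicit rate, on every time interval on which the limit solution is smooth. The proof compares the law of the particles with a product law, with the help of an auxiliary field given by Duhamel's formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A plasma or a galaxy consists of a very large number of bodies, each of which feels the weak inverse-square force of all the others. On the macroscopic scale such a system is described by the Vlasov--Poisson equation, and it is an old problem to deduce this description from Newton's laws. The corresponding limit is classical for Lipschitz forces \cite{BH,Do}. It has been extended to mildly singular forces \cite{HJ}, to bounded forces \cite{JW} and to locally square integrable forces \cite{BDJ}. Recent works reach the Coulomb force in the plane \cite{DJ} and potentials less singular than Coulomb's in space \cite{NN}. The three-dimensional Coulomb force can be treated for monokinetic data \cite{Se}, or in the presence of noise \cite{FW}. For deterministic particles with independent initial data it remains open, see \cite{NN}.

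Progress in this last case is measured by the size $r=N^{-\alpha}$ of the ball inside which the force has to be regularized. Lazarovici and Pickl \cite{LP} reached $\alpha<1/3$, which corresponds to the distance between neighbours. Grass \cite{Gr} obtained $\alpha<7/18$. Feistl-Held and Pickl \cite{FP} obtained $\alpha<5/12$, the best exponent in the literature to our knowledge. These works show that each particle stays close to the Vlasov characteristic issued from the same point.

The exponent $1/2$ is a threshold, both for the model and for that method. In a unit of time a particle passes within distance $r$ of about $Nr^2$ others. For $\alpha<1/2$ a typical particle therefore runs into the cut-off, a limitation pointed out in \cite{Gr}. On the other hand, the positions are expected to fluctuate by at least $N^{-1/2}$ around the characteristics. For $\alpha>1/2$ the characteristics thus no longer tell which pairs come within distance $r$.

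The aim of this paper is to cross this threshold. We derive the Vlasov--Poisson system from a dynamics in which almost every particle obeys the exact Coulomb law at all times. We do not remove the cut-off altogether.

Let us describe the particle systems. Let $K(x)=\pm x/|x|^3$, with either sign, and let $K_r\in C^1(\bR^3;\bR^3)$ be any odd function such that
\begin{equation}\label{kernel}
K_r(x)=K(x)\ \text{ for }|x|\ge r,\qquad |K_r(x)|+(r+|x|)|\nabla K_r(x)|\le C_0(r+|x|)^{-2}.
\end{equation}
An example is the force between two smooth radial charges of radius $r/2$. We write $z=(x,v)$ and $Z=(z_1,\dots,z_N)$. Three dynamics are involved, denoted by $(P)$ for \emph{particles}, $(V)$ for \emph{Vlasov} and $(C)$ for \emph{corrector}:
\begin{align*}
(P)\quad&\dot x_i=v_i,\qquad \dot v_i=F_i:=\frac1N\sum_{j\ne i}K_r(x_i-x_j),\qquad Z_0\text{ has law }f_0^{\otimes N};\\
(V)\quad&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\int f\,dv;\\
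(C)\quad&\big(\partial_t+v\cdot\nabla_x+E(t,x)\cdot\nabla_v+v'\cdot\nabla_{x'}+E(t,x')\cdot\nabla_{v'}\big)c_t(z,z')=-u_t^{\nr}(z,z').
\end{align*}
The source $u^{\nr}$ is defined in Section \ref{seccorr}. The flow $\Phi_N^t$ of $(P)$ is global and preserves the Lebesgue measure. We set $Z_t=\Phi_N^t(Z_0)$, and $(\cdot)_{N;k}$ denotes the marginal on $k$ particles.

Our strategy has points in common with the work of Natalini and Paul \cite{NP} on hybrid models, in which particles are coupled to a continuous field. They compare the push-forward $\Phi^t_N\#f_0^{\otimes N}$ with the tensor power of the Vlasov solution, rather than following an empirical measure. The field is eliminated by Duhamel's formula, the error in the forces is evaluated under the product law, and a Gr\"onwall argument closes the estimate. Our proof has similar features, with two differences. Where they use the Wasserstein distance, we use the logarithm $L_t$ of the ratio of the two densities, so that no stability of trajectories is needed. Moreover we attach to the Coulomb system an auxiliary field $c_t$, which anticipates the close encounters of the near future.

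The use of the ratio of densities, and the cancellations in its time derivative, belong to the relative entropy method \cite{Ya,JW}. Adding a corrector is the classical device of perturbed test functions \cite{Ku}. That time integration weakens the singularity was exploited in other ways in \cite{HJ,Gr,FP,DJ}. The specific difficulty here is that $L_t$ grows like a power $M$ of $N$. We must therefore handle all configurations whose probability under the product law exceeds $e^{-M}$, and these may contain about $M$ particles in an arbitrarily dense cluster. We isolate such particles, in the spirit of the deletion method \cite{JR}, and follow them over very short times only.

\section{The main results}

We make the following hypothesis.

\medskip\noindent\textbf{(H)} The probability density $f_0\in C^2(\bR^6)$ satisfies $f_0(z)\le Ce^{-2\delta|z|}$ for some $\delta>0$, and
\[
|\nabla f_0|+|\nabla^2f_0|\le C_\eta f_0^{1-\eta}\quad\text{for every }\eta\in(0,1).
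\]
The system $(V)$ has a classical solution on $[0,T]$ with datum $f_0$, for which $E$, $\nabla E$ and $\nabla^2E$ are continuous and bounded.

\medskip
The conditions on $f_0$ are stronger than those of \cite{FP}. They allow Gaussians, as well as compactly supported data such as $c\,e^{-1/(1-|z|^2)}\one_{|z|<1}$. For compactly supported data the solution exists for every $T$ and both signs \cite{Pf,Sc}, and the regularity of $E$ follows from Schauder estimates.

\begin{Thm}\label{main}
Assume \textup{(H)} and \eqref{kernel}. Let $r=N^{-\alpha}$ with $\frac12\le\alpha<\frac{15}{29}$, let $0<\eps<\frac{15}{29}-\alpha$, and set $M=N^{4/29+\eps}$. There is a constant $C$ such that, for all $1\le k\le N$,
\[
\sup_{t\le T}\big\|(\Phi_N^t\#f_0^{\otimes N})_{N;k}-f_t^{\otimes k}\big\|_{L^1}\le C\sqrt{kM/N}=C\sqrt k\,N^{-\frac{25}{58}+\frac\eps2}.
\]
Moreover, with probability at least $1-Ce^{-M/2}$, at most $CN^{2-2\alpha}$ particles come within distance $r$ of another particle during $[0,T]$.
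\end{Thm}

\begin{Cor}[The cut-off is not felt]\label{cor}
Let $\frac12<\alpha<\frac{15}{29}$. With probability at least $1-CN^{1-2\alpha}$, a given particle $i$ satisfies
\[
\ddot x_i(t)=\pm\frac1N\sum_{j\ne i}\frac{x_i(t)-x_j(t)}{|x_i(t)-x_j(t)|^3}\qquad\text{for all }t\in[0,T].
\]
\end{Cor}

Throughout, $N$ is large and $\jb z=(1+|z|^2)^{1/2}$. The constants $c,C>0$ do not depend on $N$. We write $a\lesssim b$ if $a\le Cb$, $a\la b$ if $a\le C_\eta N^\eta b$ for every $\eta>0$, and $a\ll b$ if $a\le N^{-c}b$. We use the scales
\[
h\simeq N^{-4/29},\qquad \tau\simeq N^{-10/29},\qquad \ell=(Nh)^{-1/2},\qquad \nu=\frac1{Nr^2}\in[1,N^{1/29}],
\]
with $T/h$ and $h/\tau$ integers. The intervals $[kh,(k+1)h)$ are called \emph{windows}, and the multiples of $\tau$ in $[0,T)$ are called \emph{grid times}. Since $\eps<\frac{15}{29}-\alpha\le\frac1{58}$, a comparison of exponents gives
\begin{gather}
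\frac1h+\frac{h^3\nu}r\lesssim MN^{-\eps},\qquad M\nu\tau^2\ll r,\qquad \frac M{Nr}\ll\tau,\label{rel1}\\
r+\nu\tau h\ll\ell\ll h,\qquad h\nu^2\lesssim N^{-2/29},\qquad M\nu h^2\ll1.\label{rel2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{main}]
The first three steps collect results proved in the later sections.

\medskip
Step 1 \emph{[Section \ref{seccorr}]}. In Section \ref{secref} we construct a positive density $g_t$, very close to $f_t$. The function
\[
L_t=\sum_{i=1}^N\big(\log g_0(z_i(0))-\log g_t(z_i(t))\big)
\]
satisfies $L_0=0$, $|\dot L_t|\le N^C$ and, for every Borel set $B$ and every $\Lambda\in\bR$,
\begin{equation}\label{change}
\bP(Z_t\in B,\ L_t\le\Lambda)\le2e^\Lambda g_t^{\otimes N}(B).
\end{equation}
There are also explicit functions $U_t,Y_t,D_t$ of the configuration such that, for $t<T$,
\begin{equation}\label{identity}
\Big|L_t-\int_0^t(U_s+D_s)(Z_s)\,ds-\sum_{0\le kh\le t}Y_{kh}(Z_{kh})+Y_t(Z_t)\Big|\la1.
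\end{equation}

\medskip
Step 2 \emph{[Section \ref{secprod}]}. For $M\le m\le M\log N$ we define a set $\cG_t(m)$ of good configurations, whose complement has $g_t^{\otimes N}$-measure at most $Ce^{-m}$. On $\cG_t(m)$ one has $|U_t|\le C_1m$ and $|Y_t|\le MhN^{-\eps/3}$.

Set $\Lambda(t)=Me^{4C_1t}$, and call a time $t$ \emph{good} if $Z_t\in\cG_t(2\Lambda(t))$, and \emph{bad} otherwise.

\medskip
Step 3 \emph{[Section \ref{secpart}]}. If the grid time $s$ is good, then for $t\in[s,s+\tau]$
\begin{equation}\label{step}
\Big|\int_s^tD_\sigma(Z_\sigma)\,d\sigma\Big|\le M\tau N^{-c}+N^C\big|\{\sigma\in[s,t]:\sigma\text{ is bad}\}\big|,
\end{equation}
and at most $CN^2r^2\tau$ particles come within distance $r$ of another one during $[s,s+\tau]$.

\medskip
Step 4 \emph{[Gr\"onwall argument]}. Let $t_*$ be the first time at which $L_t=\Lambda(t)$, with $t_*=T$ if there is none. By \eqref{change} and Step 2, for each fixed $t$,
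\[
\bP(t\le t_*,\ t\text{ is bad})\lesssim e^{\Lambda(t)}e^{-2\Lambda(t)}\le e^{-M}.
\]
We apply a union bound over the grid times, and Fubini's theorem with Markov's inequality. This gives an event $\Omega$, with $\bP(\Omega^c)\lesssim e^{-M/2}$, on which all grid times $s\le t_*$ are good and the bad times in $[0,t_*]$ have measure at most $e^{-M/2}$.

On $\Omega$, choose a good time $t<t_*$ with $t_*-t\le2e^{-M/2}$. We insert Steps 2 and 3 in \eqref{identity}, and use the trivial bound $|U_s|\le N^C$ at bad times. There are $T/h$ windows and $T/\tau$ grid times, so
\[
L_t\le2C_1\int_0^t\Lambda(s)\,ds+o(M)\le\tfrac12\Lambda(t)+o(M).
\]
As $L_{t_*}\le L_t+o(1)$, we get $L_{t_*}<\Lambda(t_*)$. Hence, on $\Omega$, we have $t_*=T$, $\sup_{t\le T}L_t\lesssim M$, and all grid times are good. Summing the last assertion of Step 3 over the grid times proves the second part of the theorem.

\medskip
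Step 5 \emph{[marginals]}. Let $H$ denote the relative entropy. Since $\Phi^t_N$ preserves volume and $f_0\le(1+N^{-2})g_0$,
\[
H(\Phi_N^t\#f_0^{\otimes N}\,|\,g_t^{\otimes N})\le N\log(1+N^{-2})+\bE L_t\lesssim M+N^C\,\bP(\Omega^c)\lesssim M.
\]
By symmetry and superadditivity, the entropy of the marginal of order $k$ relative to $g_t^{\otimes k}$ is at most $CkM/N$. We conclude by Pinsker's inequality and the bound $\|g_t^{\otimes k}-f_t^{\otimes k}\|_{L^1}\le2kN^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The particles are exchangeable. By the second part of Theorem \ref{main}, particle $i$ meets the cut-off with probability at most $CN^{1-2\alpha}+Ce^{-M/2}$.
\end{proof}

\begin{Rmk}
The exponent $15/29$ comes from \eqref{rel1}. The first relation controls the fluctuations and forces $M^4\gtrsim(Nr^3)^{-1}$. The other two control a cluster of $M$ particles and force $M^3\lesssim N^3r^5$. We do not expect this exponent to be optimal.
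\end{Rmk}

\section{Technical preliminaries}

\subsection{The reference density}\label{secref}
Let $\varphi_{\sigma,t}=(X_{\sigma,t},V_{\sigma,t})$ be the characteristic flow of $(V)$ from time $t$ to time $\sigma$. By (H) it preserves volume, has bounded first and second derivatives in $z$, and satisfies $\jb{\varphi_{\sigma,t}z}\simeq\jb z$. Let $q$ be the probability density proportional to $e^{-\delta\jb z}$, and set
\[
g_0=\frac{f_0+N^{-2}q}{1+N^{-2}},\quad g_t=g_0\circ\varphi_{0,t},\quad\varrho_t=\int g_t\,dv,\quad\psi_t=\nabla_v\log g_t,\quad E_r=K_r*\varrho_t.
\]
Clearly $\|g_t-f_t\|_{L^1}\le2N^{-2}$.

\begin{Lem}\label{ref}
Uniformly in $t\le T$ and $z$,
\[
g_t+|\nabla g_t|+\frac{|\nabla g_t|^2}{g_t}\lesssim e^{-c|z|},\qquad|\psi_t|+|\nabla\psi_t|\la1,\qquad|E_r-E|\lesssim\frac1N.
\]
\end{Lem}

\begin{proof}
By the properties of the flow, it suffices to bound $g_0$ and the first two derivatives of $\log g_0$. The first estimate follows from (H) with $\eta=1/4$, since $f_0\lesssim q^2$. For the second one, $g_0\gtrsim f_0^{1-2\eta}(N^{-2}q)^{2\eta}$ gives, for $\eta<1/2$,
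\[
f_0^{1-\eta}/g_0\lesssim N^{4\eta}(f_0/q^2)^\eta\lesssim N^{4\eta}.
\]
Finally, $K_r-K$ is odd, supported in $|x|\le r$ and bounded by $C|x|^{-2}$. As $\varrho_t$ is Lipschitz, $|(K_r-K)*\varrho_t|\lesssim r^2\le1/N$. Replacing $g_t$ by $f_t$ in $K*\varrho_t$ costs $O(N^{-2})$.
\end{proof}

\subsection{Encounters of characteristics}
Let $t$ belong to the window $[t_0,t_1)$. For $z,z'\in\bR^6$ and $\sigma\in[t,t_1]$ we put
\[
y(\sigma)=X_{\sigma,t}(z)-X_{\sigma,t}(z'),\qquad w=|z-z'|,\qquad\beta_t(z,z')=\min_{[t,t_1]}|y|,
\]
\[
p^t_b(z,z')=\jb{z-z'}^{-1}\one_{\beta_t(z,z')\le b}.
\]
We have $|y|+|\dot y|\simeq w$ and $|\ddot y|\lesssim w$.

\begin{Lem}\label{geom}\
\begin{enumerate}
\item[(i)] For $b>0$, $|\{\sigma:|y(\sigma)|\le b\}|\lesssim\min(h,b/w)$.
\item[(ii)] For $r\le b\lesssim h$ and $W\ge1$, the set $\{z':\beta_t(z,z')\le b,\ w\le W\}$ has $g_t$-measure at most $Chb^2W$. Moreover $\int p^t_b(z,z')g_t(z')\,dz'\la hb^2$.
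\item[(iii)] For $d,b>0$, the set $\{z':|y(t)|\le d,\ |y(\sigma)|\le b\}$ has $g_t$-measure at most
\[
C\min(d,b)^3\min\Big(1,\frac{\max(d,b)}{\sigma-t}\Big)^3.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(i) We may assume $b\le cw$ with $c$ small. If $|y(\sigma_0)|\le b$, then $|\dot y(\sigma_0)|\gtrsim w$. Since $\dot y$ varies by $O(hw)$ on the window, one component of $y$ is monotone with speed at least $cw$.

(ii) For $z'$ in this set, $|y|\le2b$ at one of $O(1+hW/b)$ equally spaced times. Each such time contributes a measure $O(b^3)$, because $\varrho_\sigma$ is bounded. For the integral, we sum over dyadic $W\le N^2$. The region $w>N^2$ contributes at most $N^{-2}\le hr^2$.

(iii) On this set, Taylor's formula bounds both $|\dot y(t)|$ and $|\dot y(\sigma)|$ by $C\max(d,b)/(\sigma-t)$. We compute the measure at time $t$ if $d\le b$, and at time $\sigma$ otherwise, using that $g$ and $\varrho$ are bounded.
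\end{proof}

\subsection{Concentration inequalities}
Here $z_1,\dots,z_n$, $n\le N$, are independent with law $\mu$.

We use Bernstein's inequality, also in the following form. If the $\xi_j$ are independent, centred and bounded by $a$, then for $p\ge2$
\begin{equation}\label{bern}
\Big\|\sum_j\xi_j\Big\|_{L^p}\lesssim\Big(p\sum_j\bE\xi_j^2\Big)^{1/2}+pa.
\end{equation}

We also use the inequality of Gin\'e, Lata\l a and Zinn \cite[Corollary 3.4]{GLZ}. Let $\kappa(z,z')$ be bounded and symmetric, with $\int\kappa(z,z')\mu(dz')=0$ for all $z$. Let $\|\kappa\|_{op}$ be its operator norm on $L^2(\mu)$, and let $\|\kappa\|_*=\sup_z\|\kappa(z,\cdot)\|_{L^2(\mu)}$. Then for $1\le m\le\sqrt N$, with probability at least $1-Ce^{-m}$,
\begin{equation}\label{glz}
\frac1N\Big|\sum_{i<j}\kappa(z_i,z_j)\Big|\le C\Big(\|\kappa\|_{op}\,m+\|\kappa\|_*\sqrt m+\|\kappa\|_\infty\frac{m^2}N\Big).
\end{equation}
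The constant $C$ is universal. The fourth term of the original inequality, $\|\kappa\|_*m^{3/2}N^{-1/2}$, has been absorbed in the second one.

\begin{Lem}\label{pairs}
Let $\kappa\ge0$ satisfy $\sup_z\int\kappa(z,z')\mu(dz')\le\bar\kappa$, and let $a,m>0$. Then
\[
\bP\Big(\max_j\sum_{i<j}\kappa(z_i,z_j)\le a,\quad\sum_{i<j}\kappa(z_i,z_j)\ge2N^2\bar\kappa+am\Big)\le e^{-m}.
\]
\end{Lem}

\begin{proof}
Let $\xi_j=\min(1,a^{-1}\sum_{i<j}\kappa(z_i,z_j))$. Since $e^\xi\le1+2\xi$ on $[0,1]$, we have $\bE(e^{\xi_j}\,|\,z_1,\dots,z_{j-1})\le e^{2N\bar\kappa/a}$. Multiply these bounds and apply Markov's inequality.
\end{proof}

The next lemma says that, up to probability $e^{-m}$, a sample becomes typical once $m$ points are removed. It is proved in Appendix \ref{app}.

\begin{Lem}\label{removal}
Let $\cS$ be a finite family of Borel sets and let $m>0$. With probability at least $1-e^{-m}$ there is a set $A_0$ of at most $m$ indices such that
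\[
\#\{i\notin A_0:z_i\in S\}\le e^3N\mu(S)+\log(4|\cS|)\qquad\text{for all }S\in\cS.
\]
\end{Lem}

\section{From the particles to the corrector field}\label{seccorr}

In this section we prove \eqref{change} and \eqref{identity}, and we estimate the solution of $(C)$.

On $\{L_t\le\Lambda\}$ we have $f_0^{\otimes N}(Z_0)\le2g_0^{\otimes N}(Z_0)\le2e^\Lambda g_t^{\otimes N}(Z_t)$. The volume-preserving change of variables $Z_0\mapsto Z_t$ gives \eqref{change}.

Since $g$ is constant along the characteristics,
\[
\dot L_t=-\sum_i\psi_t(z_i)\cdot(F_i-E(t,x_i)).
\]
In particular $|\dot L_t|\le N^C$. By Lemma \ref{ref},
\begin{equation}\label{force}
F_i-E(t,x_i)=\frac1N\sum_{j\ne i}\big(K_r(x_i-x_j)-E_r(t,x_i)\big)+O(1/N).
\end{equation}
For an odd kernel $J$, define
\[
u^J_t(z,z')=-J(x-x')\cdot\big(\psi_t(z)-\psi_t(z')\big)+(J*\varrho_t)(x)\cdot\psi_t(z)+(J*\varrho_t)(x')\cdot\psi_t(z').
\]
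This function is symmetric. It has mean zero in $z'$ under $g_t$, because $\int\psi_tg_t\,dv=0$. By \eqref{force},
\begin{equation}\label{Ldot}
\Big|\dot L_t-\frac1N\sum_{i<j}u_t^{K_r}(z_i,z_j)\Big|\la1.
\end{equation}

Fix a smooth radial function $\chi$, with $0\le\chi\le1$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. We split $K_r$ into $K^{\nr}=\chi(\cdot/h)K_r$ and $K^{\fr}=K_r-K^{\nr}$, and denote the corresponding functions $u^J$ by $u^{\nr}$ and $u^{\fr}$. On a window $[t_0,t_1)$, the solution of $(C)$ which vanishes at $t_1$ is
\[
c_t(z,z')=\int_t^{t_1}u^{\nr}_\sigma(\varphi_{\sigma,t}z,\varphi_{\sigma,t}z')\,d\sigma.
\]
Let $\theta_t(z,z')=\nabla_vc_t(z,z')$. Both $c_t$ and $\theta_t$ have mean zero in $z'$ under $g_t$. Inside a window, along a solution of $(P)$,
\begin{equation}\label{pairid}
\frac d{dt}c_t(z_i,z_j)+u_t^{\nr}(z_i,z_j)=(F_i-E(t,x_i))\cdot\theta_t(z_i,z_j)+(F_j-E(t,x_j))\cdot\theta_t(z_j,z_i).
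\end{equation}
We now define
\[
U_t=\frac1N\sum_{i<j}u^{\fr}_t(z_i,z_j),\qquad Y_t=\frac1N\sum_{i<j}c_t(z_i,z_j),\qquad D_t=\frac1N\sum_{i\ne j}(F_i-E(t,x_i))\cdot\theta_t(z_i,z_j).
\]
Summing \eqref{pairid} over the pairs, integrating over each window and using \eqref{Ldot}, we obtain \eqref{identity}.

Let $\cD$ be the set of the numbers $2^{-k}h$, $k\ge0$, which are at least $r$.

\begin{Lem}\label{corr}
We have $|c_t|\la\sum_{b\in\cD}b^{-1}p^t_b+h^2$, and
\begin{equation}\label{Theta}
|\theta_t|\la\Theta_t:=h\sum_{b\in\cD}b^{-2}p^t_b+h^2.
\end{equation}
The function $\Theta_t$ is symmetric. Uniformly in $z$,
\begin{gather}
\int\Theta_t(z,z')g_t(z')\,dz'\la h^2,\label{Thetamean}\\
\int\frac{|\theta_t(z,z')|+|\theta_t(z',z)|}{(r+|x-x'|)^2}\,g_t(z')\,dz'\la1.\label{diagmean}
\end{gather}
\end{Lem}

\begin{proof}
The function $K^{\nr}*\varrho_\sigma$ and its gradient are $O(h)$. The last two terms of $u^{\nr}$ therefore contribute $\la h^2$ to $c_t$ and to $\theta_t$. In the first term, the difference of the two values of $\psi_\sigma$ is $\la\min(1,w)$. Also $|\nabla_vX_{\sigma,t}|\lesssim\sigma-t$. Hence
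\begin{align}
|c_t|&\la h^2+\sum_{b\in\cD}\int_t^{t_1}\frac{\min(1,w)}{b^2}\,\one_{|y(\sigma)|\le b}\,d\sigma,\notag\\
|\theta_t|&\la h^2+\sum_{b\in\cD}\int_t^{t_1}\frac{(\sigma-t)\min(1,w)+b}{b^3}\,\one_{|y(\sigma)|\le b}\,d\sigma.\label{fine}
\end{align}
The two pointwise bounds follow from Lemma \ref{geom}(i), since $b\le h$. Lemma \ref{geom}(ii) then gives \eqref{Thetamean}.

In \eqref{diagmean}, the region $|x-x'|\ge1$ is covered by \eqref{Thetamean}, and the term $h^2$ of \eqref{fine} is harmless. In the rest we decompose $r+|x-x'|$ into dyadic scales $d$, and use \eqref{fine} and Lemma \ref{geom}(iii). Each of the $O(\log^2N)$ pairs $(d,b)$ contributes at most a constant times
\[
\frac{\min(d,b)^3}{d^2b^3}\int_0^\infty(s+b)\min\Big(1,\frac{\max(d,b)}s\Big)^3ds\lesssim\frac{\min(d,b)^3\max(d,b)^2}{d^2b^3}\le1.\qedhere
\]
\end{proof}

\section{Estimates under the product law}\label{secprod}

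In this section $t$ is fixed, and $z_1,\dots,z_N$ are independent with density $g_t$.

\begin{Def}
A family $(z_i)_{i\in R}$ is \emph{regular at time $t$} if, for all $x\in\bR^3$ and $z\in\bR^6$,
\begin{align*}
\#\{i\in R:|x_i-x|\le b\}&\le(1+Nb^3)\log^3N&&\text{for all }b>0,\\
\sum_{i\in R}p_b^t(z_i,z)&\le(1+Nhb^2)\log^3N&&\text{for all }0<b\le h.
\end{align*}
\end{Def}

A subfamily of a regular family is regular. Summing over dyadic scales, we see that a regular family satisfies, for all $x$ and $z$,
\begin{equation}\label{regsums}
\frac1N\sum_{i\in R}(r+|x_i-x|)^{-2}\la\nu,\qquad\frac1N\sum_{i\in R}\Theta_t(z_i,z)\la h\nu.
\end{equation}
For $R\subset\{1,\dots,N\}$ and $i\in R$, we put
\[
G_i^R=\frac1N\sum_{k\in R\setminus\{i\}}\big(K_r(x_i-x_k)-E_r(t,x_i)\big),\qquad Q_R=\frac1N\sum_{\substack{i,j\in R\\ i\ne j}}G_i^R\cdot\theta_t(z_i,z_j).
\]
Thus $Q_R$ is the part of $D_t$ which involves only particles of $R$, up to the error in \eqref{force}.

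\begin{Def}\label{good}
For $M\le m\le M\log N$, the set $\cG_t(m)$ consists of the configurations with the following properties. The constants $C_1,C_2$ are fixed in Proposition \ref{propgood}.
\begin{enumerate}
\item[(G1)] $|U_t|\le C_1m$ and $|Y_t|\le MhN^{-\eps/3}$.
\item[(G2)] $|Q_R|\le MN^{-\eps/5}$ for every $R$ such that $N-|R|\le MN^{\eps/4}$ and $(z_i)_{i\in R}$ is regular at time $t$.
\end{enumerate}
If $t$ is a grid time, we also require the following two properties.
\begin{enumerate}
\item[(G3)] There is a set $A_0$ of at most $m$ indices such that, for all $\sigma\in[t,t+\tau]$ and all $x,z$,
\begin{align*}
\#\{i\notin A_0:|X_{\sigma,t}(z_i)-x|\le b\}&\le C_2(1+Nb^3)\log N&&(b>0),\\
\sum_{i\notin A_0}p^t_b(z_i,z)&\le C_2(1+Nhb^2)\log^2N&&(0<b\le2h).
\end{align*}
\item[(G4)] At most $C_2N^2r^2\tau$ indices $i$ satisfy $|X_{\sigma,t}(z_i)-X_{\sigma,t}(z_j)|\le3r$ for some $j\ne i$ and some $\sigma\in[t,t+\tau]$.
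\end{enumerate}
\end{Def}

\begin{Prop}\label{propgood}
For suitable $C_1,C_2$, we have $g_t^{\otimes N}(\cG_t(m)^c)\lesssim e^{-m}$, uniformly in $t$ and $m$.
\end{Prop}

We first prove two lemmas, which lead to (G2).

\begin{Lem}\label{ltwo}
Let $R$ be fixed and let $p'=MN^\eps$. Outside an event of probability at most $N^Ce^{-p'}$, if $(z_i)_{i\in R}$ is regular, then $\sum_{i\in R}|G_i^R|^2\la1/r$.
\end{Lem}

\begin{proof}
Note that $p'\le N^{1/4}$. We split $K_r$ sharply at distance $N^{-1/4}$, and $E_r$ accordingly.

For the outer part we condition on $z_i$. The summands are centred, bounded by $CN^{1/2}$, and have variance at most $CN^{1/4}$. By Bernstein's inequality, outside an event of probability $2e^{-p'}$, their contribution to $G_i^R$ is at most
\[
C\big(p'N^{-3/4}\big)^{1/2}+Cp'N^{-1/2}\lesssim N^{-1/4}.
\]
The inner part of $E_r$ is also $O(N^{-1/4})$. These terms contribute $O(N^{1/2})=O(1/r)$ to $\sum_i|G_i^R|^2$.

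It remains to treat the inner part of $K_r$. For dyadic $b$ with $r\le b\lesssim N^{-1/4}$, let $n_i(b)$ be the number of $k\in R\setminus\{i\}$ with $|x_i-x_k|\le b$. Regularity gives $n_i(b)\la1+Nb^3$. By Lemma \ref{pairs}, $\sum_in_i(b)\la N^2b^3+p'$ outside an event of probability $e^{-p'}$. Hence
\[
\sum_{i\in R}\Big(\frac{n_i(b)}{Nb^2}\Big)^2\la\frac{(1+Nb^3)(N^2b^3+p')}{N^2b^4}\lesssim\frac1b+Nb^2+p'\nu^2\lesssim\frac1r.
\]
We conclude by summing over the $O(\log N)$ values of $b$.
\end{proof}

\begin{Lem}\label{tri}
Let $R$ be fixed and let $p=MN^{\eps/2}$. The probability that $(z_i)_{i\in R}$ is regular and $|Q_R|>MN^{-\eps/5}$ is at most $2e^{-p}$.
\end{Lem}

\begin{proof}
The quantity $Q_R$ is a sum over triples $(i,j,k)$ with $j,k\ne i$. Write $Q_R=Q'+Q''$, where $Q'$ contains the terms with $j=k$.

For a regular family, \eqref{regsums} gives $|Q'|\la h\nu+\sum_{i<j}\kappa(z_i,z_j)$, where
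\[
\kappa(z,z')=\frac{|\theta_t(z,z')|+|\theta_t(z',z)|}{N^2(r+|x-x'|)^2}.
\]
It also gives $\sup_z\sum_{i\in R}\kappa(z_i,z)\la h\nu^2$. By \eqref{diagmean} and Lemma \ref{pairs}, outside an event of probability $e^{-p}$, regularity implies
\[
|Q'|\la1+ph\nu^2\lesssim MN^{-\eps/4}.
\]

For $Q''$ we use the standard decoupling by a random partition. Let $B$ be a uniformly distributed subset of $R$, and let $B'=R\setminus B$. For distinct $i,j,k$, the event $\{j\in B,\ i,k\in B'\}$ has probability $1/8$. Therefore $Q''$ is the average over $B$ of $8\sum_{j\in B}\xi_j$, where
\[
\xi_j=\frac1N\sum_{i\in B'}G_i^{B'}\cdot\theta_t(z_i,z_j).
\]
Fix $B$ and condition on $(z_i)_{i\in B'}$. The $\xi_j$, $j\in B$, are then independent and centred. Suppose that $(z_i)_{i\in B'}$ is regular and satisfies the conclusion of Lemma \ref{ltwo}. By \eqref{regsums} we have $|G_i^{B'}|\la\nu$ and $|\xi_j|\la h\nu^2$. By the Cauchy--Schwarz inequality, \eqref{regsums} and \eqref{Thetamean},
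\[
\bE\xi_j^2\la h\nu\cdot\frac1N\sum_{i\in B'}|G_i^{B'}|^2\int\Theta_t(z_i,z')g_t(z')\,dz'\la\frac{h^3\nu}{Nr}.
\]
Thus \eqref{bern}, \eqref{rel1} and \eqref{rel2} bound the conditional $L^p$ norm of $\sum_j\xi_j$, up to a factor $N^{o(1)}$, by
\[
(ph^3\nu/r)^{1/2}+ph\nu^2\lesssim MN^{-\eps/4}.
\]
On the exceptional event of Lemma \ref{ltwo} we use $|\sum_j\xi_j|\le N^C$. Its contribution to the $L^p$ norm is at most $N^Ce^{-p'/p}$, which is negligible. Since regularity of $R$ implies that of $B'$, Minkowski's inequality gives
\[
\big\|Q''\,\one_{\{(z_i)_{i\in R}\text{ regular}\}}\big\|_{L^p}\la MN^{-\eps/4}.
\]
A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propgood}]
\emph{Property (G1).} We apply \eqref{glz} twice. For $u^{\fr}$ we have $\|u^{\fr}\|_*\la h^{-1/2}$ and $\|u^{\fr}\|_\infty\la h^{-2}$. We claim that $\|u^{\fr}\|_{op}\lesssim1$, with no loss of $N^{o(1)}$.

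Indeed, $-u^{\fr}$ is the sum of an operator and its adjoint. That operator is the one with kernel $\psi_t(z)\cdot K^{\fr}(x-x')$, composed with the projection on functions of mean zero. For $a_1,a_2\in L^2(g_t)$, the Cauchy--Schwarz inequality gives
\begin{multline*}
\Big|\iint a_1(z)\,\psi_t(z)\cdot K^{\fr}(x-x')\,a_2(z')\,g_t(z)g_t(z')\,dz\,dz'\Big|^2\\
\le\big\||K^{\fr}|*\varrho_t\big\|_\infty\,\Big\||K^{\fr}|*\int|\psi_t|^2g_t\,dv\Big\|_\infty\|a_1\|^2_{L^2(g_t)}\|a_2\|^2_{L^2(g_t)}.
\end{multline*}
The first two factors are bounded by Lemma \ref{ref}, which proves the claim. As $\sqrt{m/h}+m^2/(Nh^2)\ll M$, we obtain $|U_t|\le C_1m$.

For $c_t$, Lemmas \ref{corr} and \ref{geom}(ii) give $\|c_t\|_\infty\la1/r$ and $\|c_t\|_*\la\sqrt h$. They also give $\|c_t\|_{op}\le\sup_z\|c_t(z,\cdot)\|_{L^1(g_t)}\la h^2$. Hence
\[
|Y_t|\la Mh^2+\sqrt{Mh}+\frac{M^2}{Nr}\lesssim MhN^{-\eps/2}.
\]

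\emph{Property (G2).} There are at most $\exp(2MN^{\eps/4}\log N)$ admissible sets $R$. The claim follows from Lemma \ref{tri} and a union bound.

\emph{Property (G3).} Outside an event of probability $CNe^{-cN}$, all the $|z_i|$ are at most $N$. We apply Lemma \ref{removal} to the sets
\[
\{z':|X_{\sigma,t}(z')-x|\le b\}\quad(r\le b\le4),\qquad\{z':\beta_t(z,z')\le b,\ |z-z'|\le W\}\quad(r\le b\le8h).
\]
Here $b$ and $W\in[1,CN]$ are dyadic, and $\sigma,x,z$ run over $N^{-3}$-nets of $[t,t+\tau]$ and of balls of radius $CN$. This family has at most $N^C$ elements. Their measures are $O(b^3)$ and $O(hb^2W)$ respectively, by Lemmas \ref{ref} and \ref{geom}(ii).

Doubling $b$ and $W$ allows us to pass from the nets to arbitrary parameters in the same ranges. Summation over $W$ with weight $1/W$ then gives the bound on $\sum p_b^t$. The remaining cases are immediate. For $b<r$ we use monotonicity in $b$, and for $b>1$ the first bound is trivial. Outside the balls the first count vanishes, and the weights $\jb{z-z_i}^{-1}$ are at most $1/N$.

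\emph{Property (G4).} Fix $z$. We argue as in Lemma \ref{geom}(ii), on dyadic shells in $|z'|$, and use the exponential decay of $g$. This shows that the points $z'$ whose characteristic comes within $3r$ of that of $z$ during $[t,t+\tau]$ have measure at most $Cr^2\tau\jb z$. Moreover $\sum_i\jb{z_i}\le CN$ outside an event of probability $e^{-N}$.

Let $\xi_j$ be the indicator of the event that $\sum_{i<j}\jb{z_i}\le CN$ and that $z_j$ has such an encounter with some $z_i$, $i<j$. Given $z_1,\dots,z_{j-1}$, its mean is $O(Nr^2\tau)$. As in Lemma \ref{pairs}, $\sum_j\xi_j\lesssim N^2r^2\tau+m$ outside an event of probability $e^{-m}$. The same holds with the order of the indices reversed. Finally $m\le N^2r^2\tau$.
\end{proof}

\section{Estimates on the solution of the particle system}\label{secpart}

We now prove the assertions of Step 3. The argument is deterministic, and it follows the particles during a time $\tau$ only.

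\begin{Prop}
Let $s$ be a grid time, let $M\le m\le M\log N$, and assume that $Z_s\in\cG_s(m)$. Then, for $t\in I:=[s,s+\tau]$,
\[
\Big|\int_s^tD_\sigma(Z_\sigma)\,d\sigma\Big|\le M\tau N^{-c}+N^C\big|\{\sigma\in[s,t]:Z_\sigma\text{ violates \textup{(G2)} at time }\sigma\}\big|.
\]
Moreover, at most $C_2N^2r^2\tau$ particles come within distance $r$ of another one during $I$.
\end{Prop}

\begin{proof}
By continuity we may assume $t<s+\tau$, so that $[s,t]$ lies in one window. Let $A_0$ be given by (G3), and let $(\bar x_i,\bar v_i)(\sigma)=\varphi_{\sigma,s}z_i(s)$.

\medskip
\emph{(a) All the particles follow their characteristics.} Suppose that $|x_i-\bar x_i|\le r$ for all $i$, up to some time in $I$. Up to that time, (G3) gives
\begin{equation}\label{count}
\#\{i\notin A_0:|x_i(\sigma)-x|\le b\}\lesssim(1+Nb^3)\log N,\qquad\frac1N\sum_{i\notin A_0}|K_r(x_i(\sigma)-x)|\la\nu.
\end{equation}
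Each particle of $A_0$ exerts a force at most $C\nu$. Hence, for every $i$,
\begin{equation}\label{acc}
|F_i|+|E|\la M\nu.
\end{equation}
It follows that $|x_i-\bar x_i|\la M\nu\tau^2\ll r$, by \eqref{rel1}. By continuity, \eqref{count} and \eqref{acc} hold on all of $I$, and there
\begin{equation}\label{close}
|x_i-\bar x_i|\le r,\qquad|v_i-\bar v_i|\le r/\tau\qquad\text{for all }i.
\end{equation}
Together with (G4), this proves the last assertion of the proposition.

We also deduce a bound on a single encounter. Let $w=|z_i(s)-z_j(s)|$. By \eqref{close}, $|z_i-z_j|\lesssim w+r/\tau$ on $I$, and $r+|x_i-x_j|\simeq r+|\bar x_i-\bar x_j|$. Lemma \ref{geom}(i), summed over dyadic $b\ge r$, gives
\begin{equation}\label{enc}
\int_I|K_r(x_i-x_j)|\,|\psi_\sigma(z_i)-\psi_\sigma(z_j)|\,d\sigma\la\Big(\min(1,w)+\frac r\tau\Big)\min\Big(\frac\tau{r^2},\frac1{rw}\Big)\lesssim\frac1{r\jb w}.
\end{equation}

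\medskip
\emph{(b) Most particles remain regular.} For $i\notin A_0$, let
\[
\iota_i=\frac1N\sum_{k\in A_0}\int_I|K_r(x_i-x_k)|\,d\sigma
\]
be the impulse received from $A_0$. By \eqref{count}, $\sum_{i\notin A_0}\iota_i\la M\nu\tau$. Define
\[
A=A_0\cup\{i\notin A_0:\iota_i>\nu\tau\},\qquad R=\{1,\dots,N\}\setminus A.
\]
Then $|A|\la M$. The set $R$ depends on the motion during $I$. This is harmless, because (G2) holds for all admissible sets at once.

For $i\in R$, \eqref{count} and the definition of $A$ give $|v_i-\bar v_i|\la\nu\tau$ on $I$. Let $\sigma\in[s,t]$. Until the end of the window, the characteristic issued from $z_i(\sigma)$ at time $\sigma$ stays within distance $N^{o(1)}(r+\nu\tau h)\le\ell$ of $\bar x_i$, by \eqref{rel2}. Consequently, for every $z$ and $b\le h$,
\[
p_b^\sigma(z_i(\sigma),z)\lesssim p^s_{b+\ell}(z_i(s),\varphi_{s,\sigma}z).
\]
Since $Nh\ell^2=1$, (G3) and \eqref{count} show that $(z_i(\sigma))_{i\in R}$ is regular at every time $\sigma\in[s,t]$.

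We now split $\int_s^tD_\sigma\,d\sigma$ according to the type of the pair $\{i,j\}$.

\medskip
\emph{(c) Pairs in $R$.} By \eqref{force}, for $i\in R$,
\[
|F_i-E(\sigma,x_i)-G_i^R|\lesssim\frac1N\sum_{k\in A}\big(1+|K_r(x_i-x_k)|\big)+\frac1N.
\]
By \eqref{regsums}, the sum of these errors over $i\in R$ is $\la M\nu$. Again by \eqref{regsums}, $N^{-1}\sum_{j\in R}|\theta_\sigma(z_i,z_j)|\la h\nu$. The part of $D_\sigma$ due to pairs in $R$ therefore differs from $Q_R$ by $\la Mh\nu^2$. We have $|Q_R|\le MN^{-\eps/5}$ when (G2) holds at time $\sigma$, and $|Q_R|\le N^C$ always.

\medskip
\emph{(d) Pairs in $A$.} For these pairs we integrate the left-hand side of \eqref{pairid} instead of the right-hand side. We have $|c_\sigma|\la1/r$ by Lemma \ref{corr}, and $\int_I|u^{\nr}_\sigma(z_i,z_j)|\,d\sigma\la1/r$ by \eqref{enc}. These pairs contribute $\la M^2/(Nr)$ in total.

\medskip
\emph{(e) Pairs with $i\in A$ and $j\in R$.} We separate from $u^{\nr}$ its innermost part
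\[
u'_\sigma(z,z')=-\chi\Big(\frac{x-x'}\ell\Big)K_r(x-x')\cdot\big(\psi_\sigma(z)-\psi_\sigma(z')\big).
\]
Let $c'$ be its Duhamel integral, and let $\theta'=\nabla_vc'$. The identity \eqref{pairid} holds for $u',c',\theta'$. The proof of Lemma \ref{corr} gives
\[
|c'_\sigma|\la\frac{p^\sigma_\ell}r,\qquad|\theta_\sigma-\theta'_\sigma|\la h\sum_{b\in\cD,\ b\ge\ell/2}b^{-2}p_b^\sigma+h^2.
\]

For the part $\theta'$ we integrate the left-hand side of \eqref{pairid}. By \eqref{close} and \eqref{enc},
\[
\int_s^t|u'_\sigma(z_i,z_j)|\,d\sigma\la\frac1r\,p^s_{2\ell}(z_i(s),z_j(s)).
\]
We sum over $j\in R$, using the regularity of $R$ at times $s$ and $t$, and $Nh\ell^2=1$. Each $i\in A$ then contributes $\la1/(Nr)$.

For the part $\theta-\theta'$ we use the right-hand side of \eqref{pairid}. Regularity gives
\[
\frac1N\sum_{j\in R}\Big(|(\theta_\sigma-\theta_\sigma')(z_i,z_j)|+|(\theta_\sigma-\theta_\sigma')(z_j,z_i)|\Big)\la\frac h{N\ell^2}+h^2=2h^2.
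\]
By \eqref{acc}, each $i\in A$ contributes $\la\tau M\nu h^2$.

\medskip
We add (c), (d) and (e). Apart from the times at which (G2) fails, the total is
\[
\la M\tau\Big(N^{-\eps/5}+h\nu^2+\frac M{Nr\tau}+M\nu h^2\Big).
\]
Each term in the parentheses is $\ll1$, by \eqref{rel1} and \eqref{rel2}. This proves the proposition, hence \eqref{step}, and completes the proof of Theorem \ref{main}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{removal}}\label{app}

Let $n(S)=e^3N\mu(S)+\log(4|\cS|)$. As long as some $S\in\cS$ contains more than $n(S)$ of the remaining points, we remove all the remaining points of $S$. The procedure stops, and we let $A_0$ be the set of removed indices. It remains to bound $\bP(|A_0|>m)$.

If $|A_0|>m$, there are $k\ge1$, sets $S_1,\dots,S_k\in\cS$, and integers $n_l>n(S_l)$ with $\sum_ln_l>m$, such that $S_1,\dots,S_k$ contain disjoint groups of $n_1,\dots,n_k$ sample points. For given $k$, $S_l$ and $n_l$, the probability of this is at most
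\[
\prod_{l=1}^k\frac{(N\mu(S_l))^{n_l}}{n_l!}\le\prod_{l=1}^k\Big(\frac{eN\mu(S_l)}{n_l}\Big)^{n_l}\le\prod_{l=1}^ke^{-2n_l}\le e^{-m}\prod_{l=1}^ke^{-n_l}.
\]
Now $\sum_{S\in\cS}\sum_{n>n(S)}e^{-n}\le1/2$. Summing over all the choices, we get $\bP(|A_0|>m)\le e^{-m}\sum_{k\ge1}2^{-k}=e^{-m}$.\qed

\end{document}
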